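\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Type II Singularities of the $H^\alpha$ Flow]{Classification and Stability of Type II Singularities for Convex Flows by Sublinear Powers of the Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Type II singularities of closed convex surfaces in $\R^3$ moving with speed $H^\alpha$, $1/2<\alpha<1$. Each is a needle with round cross-section, whose curvature blows up at exactly the rate $(T-t)^{-1/(2\alpha)}$. In every dimension we also prove a local regularity theorem at shrinking cylinders, which shows that singularities of this kind are stable without any symmetry assumption.
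\end{abstract}

\maketitle

\section{Introduction.}

A closed strictly convex hypersurface of $\R^{n+1}$, $n\ge2$, moving by
\begin{equation}\label{flow}
\partial_tX=-H^\alpha\nu,\qquad\alpha>0,
\end{equation}
shrinks to a point $p$ at a finite time $T$ \cite{S05}. The basic problem is to describe its shape as it disappears. The singularity is of \emph{Type I} if $\max H\le C(T-t)^{-1/(1+\alpha)}$, as for a sphere, and of \emph{Type II} otherwise.

For $\alpha=1$ Huisken \cite{Hu} proved that the hypersurface becomes round. Schulze \cite{S06} proved the same for $\alpha>1$ under a pinching assumption. Below homogeneity one the sphere remains linearly stable down to $n/(n+2)$. In two neighboring problems it attracts every convex solution throughout that range: for curves by the work of Andrews \cite{A98,A03}, and for powers of the Gauss curvature by Andrews, Guan and Ni \cite{AGN} and Brendle, Choi and Daskalopoulos \cite{BCD}.

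The flow \eqref{flow} with $\alpha<1$ behaves differently. Spheres are the only closed strictly convex self-similar solutions when $\alpha\ge1$ \cite{GLM}, but Silva Neto \cite{SN} recently found others for $n/(n+2)<\alpha<1$. His examples are of Type I. They leave open what the Type II singularities are, and whether a singularity that is not round can always be removed by perturbing the initial data. We answer the first question for surfaces when $1/2<\alpha<1$, which is the range in which the sphere is strictly stable. We answer the second, negatively, in all dimensions when $1/3<\alpha<1$.

Throughout, $0<\alpha<1$, and a \emph{solution} is a smooth, closed, strictly convex solution $M_t=\partial K_t$ of \eqref{flow}. We encode it by the function $U:K_0\to[0,T]$ with $U=T-t$ on $M_t$ and $U(p)=0$. For $1\le m\le n-1$ write $x=(y,z)\in\R^{m+1}\times\R^{n-m}$ and $Z_R=\{|y|\le R,\ |z|\le R\}$. The shrinking cylinder $S^m\times\R^{n-m}$ corresponds to $c_m|y|^{1+\alpha}$, where $c_m=m^{-\alpha}/(1+\alpha)$.

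\begin{defn}
A solution has a \emph{nondegenerate $m$-cylindrical singularity} if there are Euclidean coordinates centered at $p$, a positive definite quadratic form $Q$ on $\R^{n-m}$ and $\gamma_0>0$ such that
\begin{equation}\label{expansion}
U(y,z)=c_m|y|^{1+\alpha}+Q(z)+O\big(|x|^{\gamma_0}(|y|^{1+\alpha}+|z|^2)\big)\qquad\text{as }x\to0.
\end{equation}
\end{defn}

Our first theorem says that closeness to a cylinder at a single scale forces this behavior.

\begin{thm}\label{reg}
\textbf{(Local regularity at a cylinder)} Let $\frac m{m+2}<\alpha<1$. There is $\delta_*=\delta_*(n,m,\alpha)>0$ with the following property. If a solution satisfies $p=0$, $Z_1\subset K_0$ and
\[
\big|U-c_m|y|^{1+\alpha}\big|\le\delta_*\quad\text{on }Z_1,
\]
then it has a nondegenerate $m$-cylindrical singularity.
\end{thm}

The lower bound on $\alpha$ is the condition for strict linear stability of $S^m$. The upper bound makes $Q(z)$ a decaying perturbation of the cylinder. At $\alpha=1$ the two leading terms of \eqref{expansion} have the same homogeneity; for the second order behavior of the arrival time in that case see Colding and Minicozzi \cite{CM}. Since the error in \eqref{expansion} is small relative to the leading terms even along the axis, the expansion describes the whole hypersurface, including its tips.

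\begin{cor}\label{rate}
\textbf{(Shape and blow-up rate)} At a nondegenerate $m$-cylindrical singularity, $(T-t)^{-1/(1+\alpha)}M_t$ converges locally smoothly to a round cylinder, and $(T-t)^{-1/2}K_t$ converges in Hausdorff distance to the flat ellipsoid $\mathcal E=\{y=0,\ Q(z)\le1\}$. If $R_{\mathcal E}$ is the largest semi-axis of $\mathcal E$, then
\[
\lim_{t\to T}\,(T-t)^{\frac1{2\alpha}}\max_{M_t}H=(R_{\mathcal E}/2)^{1/\alpha}.
\]
In particular the singularity is of Type II.
\end{cor}

\begin{cor}\label{stable}
\textbf{(Stability)} Let $\frac m{m+2}<\alpha<1$. Among smooth strictly convex bodies, those which develop a nondegenerate $m$-cylindrical singularity form a nonempty set that is open in the Hausdorff topology. Hence for every $n\ge2$ and $\frac13<\alpha<1$, the bodies which shrink to round points are not dense.
\end{cor}

For surfaces we show that there is no other way to degenerate.

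\begin{thm}\label{class}
\textbf{(Classification of Type II singularities)} Let $n=2$ and $\frac12<\alpha<1$. Every solution satisfies exactly one of the following.
\begin{enumerate}
\item The singularity is of Type I, and the inradius and diameter of $K_t$ are both comparable to $(T-t)^{1/(1+\alpha)}$.
\item The singularity is nondegenerate $1$-cylindrical.
\end{enumerate}
\end{thm}

Thus only two blow-up rates occur for convex surfaces, and every Type II singularity is stable. We do not classify the limits in case (1). Nor do we claim a classification for $n\ge3$, where the examples of \cite{SN} are further candidates for the cross-section.

Theorem \ref{reg} is proved by improvement of flatness, following the scheme of Caffarelli \cite{Ca} and Savin \cite{Sa}. The difficulty is that the linearization breaks down along the axis $y=0$, which is where the tips are. Section 3 supplies a comparison principle that crosses the axis with only a quadratic error. We prove Theorem \ref{reg} in Section 4, the corollaries in Section 5, and Theorem \ref{class} in Section 6. Section 7 gives the examples needed for Corollary \ref{stable}.

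\section{Background on the Flow by Powers of the Mean Curvature.}

\subsection{Classical results}
Besides the existence theorem of \cite{S05} (see also \cite{AMZ}) and the avoidance principle, we use the following three results.

\begin{thm}[Andrews \cite{A94}]\label{harnack}
Let $F(\xi,t)$ be the speed $H^\alpha$ of a solution at the point with outer normal $\xi$. Then $t^{\alpha/(1+\alpha)}F(\xi,t)$ is nondecreasing in $t$.
\end{thm}

\begin{thm}[Andrews \cite{A98,A03}]\label{curves}
Let $\frac13<\alpha<1$. The boundary of any planar convex body with interior is the Hausdorff limit, as $t\to0$, of a smooth strictly convex flow of curves with speed $\kappa^\alpha$. These curves shrink to a point, and after rescaling about that point they converge smoothly to a circle.
\end{thm}

\begin{thm}[Y.~Wang {\cite[Corollary 1.2]{YW}}]\label{small}
Let $\varphi$ be a smooth solution of $u_t=\mathcal F(D^2u,Du,u,x)$. Suppose $\mathcal F$ is nondecreasing in $D^2u$, and is smooth and uniformly elliptic near the $2$-jet of $\varphi$. Then solutions sufficiently close to $\varphi$ in $L^\infty$ satisfy uniform interior parabolic $C^{2,1/2}$ estimates.
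\end{thm}

By interpolation and Schauder theory, solutions converging uniformly to $\varphi$ therefore converge smoothly in the interior. We apply this to radial graphs over a shrinking cylinder, writing the speed as $(H_+)^\alpha$.

We also need a convexity estimate. Its proof uses Andrews' refinement \cite{A07} of the tensor maximum principle.

\begin{lem}\label{convex}
For each solution there is $c>0$ such that the least principal curvature satisfies $\kappa_1\ge cH^\alpha$ on $[0,T)$.
\end{lem}

\begin{proof}
Put $F=H^\alpha$, $F'=\alpha H^{\alpha-1}$ and $S=h-cF\,\mathrm{Id}$, where $h$ is the Weingarten map and $c$ is so small that $S>0$ initially. The standard evolution equations give
\[
(\partial_t-F'\Delta)S=F'|h|^2S+(1-\alpha)Fh^2-(1-\alpha)\frac{F'}H\nabla H\otimes\nabla H.
\]
Suppose $S$ first acquires a null vector $e_1$ at some point. Complete it to a principal frame and put $\tau=\kappa_1/H$. There $\partial_tS_{11}\le0$ and $\nabla S_{11}=0$, so $\nabla_1h_{11}=\alpha\tau\nabla_1H$. Extend $e_1$ to a field $v$ with $\nabla_1v=0$ and $\nabla_jv=-(\nabla_1H/H)e_j$ for $j\ge2$ at the point. By the Codazzi equations,
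\[
0\le\Delta\big(S(v,v)\big)=\Delta S_{11}+\big(2(1-n\tau)-4(1-\alpha\tau)\big)\frac{(\nabla_1H)^2}H\le\Delta S_{11}-2\frac{(\nabla_1H)^2}H.
\]
Hence $\partial_tS_{11}\ge(1-\alpha)F\kappa_1^2>0$, a contradiction.
\end{proof}

\subsection{The level set formulation}
The function $U$ is continuous and has convex sublevel sets. Away from $p$ it is smooth and positive, with $|\nabla U|=H^{-\alpha}$. Lemma \ref{convex} says that
\begin{equation}\label{tangential}
D^2U(\xi,\xi)\ge c|\xi|^2\qquad\text{whenever }\xi\perp\nabla U.
\end{equation}
If $U$ comes from a solution, so does $\lambda^{-(1+\alpha)}U(\lambda x)$.

In Sections 3, 4 and 7 we multiply time by $m^\alpha$. With $\beta=1/\alpha-1$ and $\nu=\nabla U/|\nabla U|$, the equation becomes
\[
N[U]:=\Delta U-D^2U(\nu,\nu)-m|\nabla U|^{-\beta}=0.
\]
Write $y=r\omega$ with $r=|y|$. The cylinder is now $U_0=r^{1+\alpha}/(1+\alpha)$, and the linearization of $N$ at $U_0$ is
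\begin{equation}\label{lin}
\mathcal LV=\frac m{\alpha r}V_r+\frac1{r^2}\Delta_\omega V+\Delta_zV.
\end{equation}
The equation $\mathcal LV=0$ is parabolic in the direction of decreasing $r$. Its solutions include $r^{\mu_l}Y(\omega)$, where $Y$ is a spherical harmonic of degree $l$ and $\mu_l=\alpha l(l+m-1)/m$. They also include
\[
\widehat q=q(z)-\frac\alpha{2m}(\Delta q)\,r^2
\]
for every polynomial $q$ of degree at most two. We have $\mu_1=\alpha$. The condition $\alpha>m/(m+2)$ is equivalent to $\mu_2>1+\alpha$, and also to $\mu_3>3$.

\section{A Comparison Principle Across the Axis.}

We start with the usual first contact argument, expressed in terms of $U$.

\begin{lem}\label{touch}
Let $W$ be continuous on a compact set $D\subset K_0$. Suppose the maximum $s$ of $W$ on $\{U\le W\}$ is positive, and is attained at an interior point $x_0$ of $D$ which is not a local maximum of $W$. Then $U(x_0)=s$. If moreover $W$ is $C^2$ near $x_0$ and $\nabla W(x_0)\ne0$, then $N[W](x_0)\le0$.
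\end{lem}

\begin{proof}
We have $U>W$ on $\{W>s\}$, and this set accumulates at $x_0$. So $U(x_0)=s$, and $U$ is smooth near $x_0$. Under the second hypothesis $U\ge W$ on $\{W\ge s\}$ near $x_0$. Hence $\nabla U=\lambda\nabla W$ at $x_0$ with $\lambda\ge1$, and $D^2U\ge\lambda D^2W$ on $\nu^\perp$. Taking traces gives $\Delta W-D^2W(\nu,\nu)\le m\lambda^{-1-\beta}|\nabla W|^{-\beta}$.
\end{proof}

Let $\Gamma\subset\{r\le C_0\}\subset\R^{m+1}$ be a convex body with $0$ in its interior. A function $G(y)$ on $\Gamma$, smooth away from $0$, will be called a \emph{profile with constant $C_0$} if
\begin{gather*}
C_0^{-1}r^{1+\alpha}\le G\le C_0r^{1+\alpha},\qquad C_0^{-1}r^\alpha\le|\nabla G|\le C_0r^\alpha,\qquad|D^2G|\le C_0r^{\alpha-1},\\
G_{\mathbf{nn}}\ge C_0^{-1}r^{\alpha-1}\quad\text{for }r\le C_0^{-1},\qquad\text{where }\mathbf n=\nabla G/|\nabla G|.
\end{gather*}
For a profile define $\rho$, $E$ and $\eta$ by
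\begin{gather*}
G=\frac{\rho^{1+\alpha}}{1+\alpha},\qquad\Delta G-G_{\mathbf{nn}}=m|\nabla G|^{-\beta}(1+E),\\
\eta=\sup_\Gamma\Big(\big||\nabla G|^\beta-\rho^{1-\alpha}\big|+|\rho^2-r^2|\Big).
\end{gather*}
The number $\eta$ is bounded in terms of $C_0$. For $G=U_0$ we have $E=\eta=0$.

\begin{prop}\label{comp}
Let $G$ be a profile and let $D\subset K_0\cap(\Gamma\times\R^{n-m})$ be compact. Let $q(z)$ be a polynomial of degree at most two with $|\nabla q|+|D^2q|\le\epsilon$ on $D$, where $\epsilon>0$. Put
\[
P=G+\widehat q,\qquad e=\epsilon^2+\epsilon\eta+\sup|E|.
\]
If $\epsilon+\sup|E|$ is sufficiently small, then on $D$
\[
\min_{\partial D}(U-P)-Ce\le U-P\le\max_{\partial D}(U-P)+Ce.
\]
The smallness threshold and $C$ depend only on $n,\alpha,C_0$.
\end{prop}

\begin{proof}
We use barriers of the form
\[
W=\int_0^{\rho(y)}\psi(t)\,t^\alpha\,dt+q(z),\qquad0\le\psi\le2.
\]
Put $a=|\nabla G|$, $g=|\nabla W|=(\psi^2a^2+|\nabla q|^2)^{1/2}$ and $\lambda=-\frac\alpha m(\Delta q)\rho^{1-\alpha}$. Then $a^\beta\Delta q/m=-(1+\beta)\lambda+O(\epsilon\eta)$. Since $D^2W$ is block diagonal, wherever $r>0$ and $g>0$ we find
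\begin{equation}\label{NW}
\frac{a^\beta}mN[W]=\psi-(1+\beta)\lambda-\Big(\frac ga\Big)^{-\beta}+\frac{|\nabla q|^2}{g^2}\,b+O(e).
\end{equation}
Here
\[
b=\frac{a^\beta}m\big(\psi G_{\mathbf{nn}}+\psi'\rho^{-\alpha}a^2-D^2q(\zeta,\zeta)\big),
\]
and $\zeta$ is a unit vector parallel to $\nabla q$. Below, $K$ is a large constant, fixed before the smallness threshold. The constants $C$ do not depend on $K$.

\medskip
\emph{Lower barrier.} Take $\psi=1+\lambda+Ke$. Then $|\psi'|\rho^{-\alpha}a^2\le C\epsilon$, so $b\ge0$ for $r\le C_0^{-1}$. For $r\ge C_0^{-1}$ we have $|b|\le C$ and $|\nabla q|^2/g^2\le C\epsilon^2$. Also
\[
(g/a)^{-\beta}\le\psi^{-\beta}\le1-\beta(\lambda+Ke)+C(\epsilon^2+K^2e^2).
\]
Thus \eqref{NW} is at least $(1+\beta)Ke-Ce-CK^2e^2$, which is positive.

Add a constant to $W$ so that $W<U$ on $\partial D$. We claim that $W\le U$ on $D$. If not, Lemma \ref{touch} applies, because $U\ge0$ and $W$ has no interior local maximum. Since $N[W]>0$ for $r>0$, the contact point $x_0$ lies on the axis. Near $x_0$ the smooth hypersurface $\{U=s\}$ is contained in $\{W\le s\}$. As $m+1\ge2$, its tangent space contains a unit vector of $\R^{m+1}\times\{0\}$. Along a curve in the hypersurface with this initial velocity, $W\ge s+ct^{1+\alpha}-Ct^2>s$ for small $t>0$. This contradiction proves the claim.

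\medskip
\emph{Upper barrier.} Put $\chi=K\epsilon^2\rho^{-2\alpha}$ and take $\psi=(1+\lambda-Ke-\chi)_+$. The expression in parentheses is increasing in $\rho$ where $\chi\ge1/2$ and is positive elsewhere. So it has a single zero $\rho_0>0$.

For $\rho<\rho_0$ we have $W=q$, and $N[W]\le C\epsilon-m\epsilon^{-\beta}<0$ wherever $g>0$. For $\rho\ge\rho_0$ we have
\[
\chi\le2,\qquad|b|\le C,\qquad|\nabla q|^2/a^2\le C\chi/K.
\]
Fix a small $\tau>0$, and then take $K$ large compared with $\tau^{-2}$. Where $\psi<\tau$ we get $(g/a)^2\le2\tau^2$, so \eqref{NW} is at most $C-(2\tau^2)^{-\beta/2}<0$. Where $\psi\ge\tau$ we get
\[
\frac ga\le\psi+\frac{C\chi}{K\tau},\qquad\frac{|\nabla q|^2}{g^2}\le\frac{C\chi}{K\tau^2}.
\]
Since $t^{-\beta}\ge1-\beta(t-1)$, in this case \eqref{NW} is at most
\[
-(1+\beta)(Ke+\chi)+Ce+\frac{C\chi}{K\tau^2}<0.
\]
The function $W$ is $C^1$. Along $\rho=\rho_0$ it is touched from above by the smooth continuation of its outer piece, to which the computation applies.

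It follows that $U-W$ has no interior maximum away from $p$. At such a point we would have $\nabla W=\nabla U\ne0$ and $0=N[U]\le N[W]$. An interior maximum at $p$ would make $p$ a strict local minimum of $W$. But $W$ has none: it is independent of $y$ for $\rho\le\rho_0$, and its gradient is nonzero elsewhere. So $U-W$ attains its maximum on $\partial D$.

\medskip
Finally, both barriers differ from $P$ by $O(Ke)$, since
\[
\int_0^\rho K\epsilon^2t^{-2\alpha}\,t^\alpha\,dt=\frac{K\epsilon^2\rho^{1-\alpha}}{1-\alpha}.
\]
The convergence of this integral is where we need $\alpha<1$.
\end{proof}

\section{A Local Regularity Theorem at the Cylinder.}

In this section we prove Theorem \ref{reg}, so $m/(m+2)<\alpha<1$. We write $|q|$ for the largest absolute value of a coefficient of $q$.

\subsection{The linear equation}

\begin{lem}\label{linear}
Suppose $\mathcal LV=0$ and $|V|\le1$ on $\{0<r<1,\ |z|<1\}$. There is a smooth function $v(z)$ with $|V-v|\le Cr^\alpha$ for $r\le1/2$, $|z|\le3/4$. Moreover, on $Z_{1/2}$,
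\begin{equation}\label{Vexp}
\big|V-\widehat{q_0}-r^\alpha\omega\cdot(a_0+Bz)-r^{\mu_2}Y(\omega)\big|\le C|x|^{2+\alpha}.
\end{equation}
Here $q_0$ is a polynomial of degree at most two, $a_0$ is a vector, $B$ is a matrix and $Y$ is a spherical harmonic of degree two. All four are bounded by $C=C(n,m,\alpha)$.
\end{lem}

\begin{proof}
Put $\tau=-\alpha r^2/(2m)\in(\tau_0,0)$. We first note a fact about the heat equation. If $f_\tau\le\Delta_zf$ and $0\le f\le|\tau|^{-k}$ for some $k$, then $f\le C$ on each compact subset of $\{|z|<1\}\times(\tau_0,0]$. To see this, multiply by a cutoff, apply Duhamel's formula, and integrate the term containing $\nabla f$ by parts. Where the time derivative of the cutoff is nonzero, $f$ is bounded. Where its space derivatives are nonzero, the heat kernel from time $\tau'$ to time $\tau$ and its gradient are at most $C(\tau-\tau')^k\le C|\tau'|^k$.

Let $V_l$ be the projection of $V$ onto the harmonics of degree $l$. The coefficients of $r^{-\mu_l}V_l$ solve the heat equation in $(z,\tau)$. Applying the preceding fact to their squares, we see that for $l\le2$ they are locally bounded. Hence they are smooth up to $\tau=0$ with uniform estimates. Their Taylor expansions give the terms in \eqref{Vexp}, with errors $O(|x|^3)$, $O(|x|^{2+\alpha})$ and $O(|x|^{\mu_2+1})$ respectively.

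For $V'=V-V_0-V_1-V_2$, the function $r^{-2\mu_3}\int(V')^2d\omega$ is a subsolution of the heat equation, so it is locally bounded as well. Interior estimates for \eqref{lin} at scale $r$ give $|V'|\le Cr^{\mu_3}$. Since $\mu_2+1>2+\alpha$ and $\mu_3>3$, the lemma follows with $v=V_0|_{r=0}$.
\end{proof}

\subsection{The model functions}
The mode $r^{\mu_2}Y$ may be larger than $|x|^2$, so we build its nonlinear corrections into the model. Put
\[
\sigma=\mu_2-1-\alpha>0,\qquad\sigma'=\min\{\sigma,1-\alpha\},\qquad J=\lfloor(1-\alpha)/\sigma'\rfloor\ge1,
\]
and fix
\begin{equation}\label{gamma}
0<\gamma<\min\{\alpha,\ \sigma',\ (J+1)\sigma'-(1-\alpha)\}.
\end{equation}
For a small spherical harmonic $A$ of degree two, let
\[
G_A=U_0+\sum_{j=1}^Jr^{1+\alpha+j\sigma}Y_j(\omega),\qquad Y_1=A.
\]
To determine the other $Y_j$, expand $r^{1-\alpha}N[G_A]$ in powers of $r^\sigma$. The coefficient of $r^{j\sigma}$ is $\big(\Delta_\omega+\frac m\alpha(1+\alpha+j\sigma)\big)Y_j$ plus an expression in $Y_1,\dots,Y_{j-1}$. It vanishes for $j=1$. For $2\le j\le J$ the operator is invertible, because $\mu_2<1+\alpha+j\sigma\le2<\mu_3$. We choose $Y_j$ to make the coefficient vanish.

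Each $Y_j$ is then a homogeneous polynomial of degree $j$ in $A$, so
\[
\theta^{-(1+\alpha)}G_A(\theta y)=G_{\theta^\sigma A}(y).
\]
On the unit ball, $G_A$ is a profile with a fixed constant, with $E=O(|A|^{J+1})$ and $\eta=O(|A|)$. We set
\[
P_{A,q}=G_A+\widehat q,\qquad e(A,q)=|q|^2+|q||A|+|A|^{J+1}.
\]
Since $\mathcal L\widehat q=0$, we have $N[P_{A,q}]=O(e(A,q))$, together with its derivatives, on compact subsets of $Z_1\setminus\{r=0\}$.

We record how the extinction point constrains the model. Suppose $p\in Z_1\cap\{z=0\}$ and $|U-P_{A,q}|\le\delta$ on $Z_1$, with $A$ and $D^2q$ small. Then $P_{A,q}(y,0)\ge q(0)+cr^{1+\alpha}$. From $U\ge0=U(p)$ we obtain
\begin{equation}\label{center}
q\ge-\delta\ \text{ on }\{|z|\le1\},\qquad|q(0)|\le\delta,\qquad|p|^{1+\alpha}\le C\delta.
\end{equation}

\subsection{Improvement of flatness}

\begin{prop}\label{improve}
There are $\theta\in(0,\frac14)$, $\epsilon_0>0$ and $C$ with the following property. Suppose $Z_1\subset K_0$, $p\in Z_1\cap\{z=0\}$ and
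\[
\sup_{Z_1}|U-P_{A,q}|\le\delta,\qquad\delta+|A|+|q|\le\epsilon_0,\qquad e(A,q)\le\epsilon_0\delta.
\]
Then there are $A'$, $q'$ and a rigid motion $\Phi$ such that $\Phi^{-1}(p)\in\{z=0\}$ and
\[
|A'-A|+|q'-q|+\sup_{Z_1}|\Phi-\mathrm{id}|\le C\delta,\qquad\sup_{Z_\theta}|U\circ\Phi-P_{A',q'}|\le\theta^{2+\gamma}\delta.
\]
\end{prop}

\begin{proof}
Since $\gamma<\alpha$, we can fix $\theta$ so that the right side of \eqref{Vexp} is at most $\frac12\theta^{2+\gamma}$ on $Z_\theta$. The constant $C$ will also come from Lemma \ref{linear}. If no $\epsilon_0$ works, there are counterexamples $U_i$, $P_i=P_{A_i,q_i}$, $\delta_i$ with
\[
\delta_i+|A_i|+|q_i|\to0,\qquad e(A_i,q_i)=o(\delta_i).
\]
By \eqref{center}, $p_i\to0$. Put $V_i=(U_i-P_i)/\delta_i$, so that $|V_i|\le1$.

\medskip
\emph{Step 1: convergence away from the axis.} Let $(z,s)$ range over a compact subset of $\{|z|<1\}\times(0,\frac1{1+\alpha})$. For large $i$ the point $(0,z)$ is interior to the convex set $\{U_i\le s\}$. So $\{U_i=s\}$ is a smooth radial graph $r=u_i(\omega,z,s)$ there. The functions $u_i$ converge uniformly to $R(s)=((1+\alpha)s)^{1/(1+\alpha)}$, and hence smoothly by Theorem \ref{small}.

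The level sets of $P_i$ are graphs $r=\bar u_i$, which also converge smoothly to $R$. They solve the graphical flow equation up to an error $o(\delta_i)$ in $C^1$. Thus $(u_i-\bar u_i)/\delta_i$ is locally bounded and solves a linear uniformly parabolic equation, with convergent coefficients and right side tending to zero. By Schauder estimates a subsequence converges to a solution $\varphi$ of the linearized flow equation. With $R$ as the variable in place of $s$, that equation reads
\[
\varphi_R=-\frac\alpha R\varphi-\frac{\alpha R}m\big(R^{-2}\Delta_\omega\varphi+\Delta_z\varphi\big).
\]
On $r=u_i$ we have $U_i-P_i=-(r^\alpha+o(1))(u_i-\bar u_i)$. Therefore $V_i\to V=-r^\alpha\varphi$ locally uniformly on $\{0<r<1,\ |z|<1\}$, and $\mathcal LV=0$. Extend $V$ to the axis by the function $v$ of Lemma \ref{linear}.

\medskip
\emph{Step 2: convergence up to the axis.} Given $\kappa>0$, choose $K\ge32$ so that $|v(z)-v(z_0)|\le\kappa+K|z-z_0|^2$ for $|z|,|z_0|\le3/4$. Then choose $r_0$ so small that $nKr_0^2\le\kappa$ and that $|V-v|\le\kappa/2$ for $r\le r_0$, $|z|\le3/4$. For $|z_0|\le1/2$ put
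\[
D=\{r\le r_0,\ |z-z_0|\le\tfrac14\},\qquad q_i^\pm=q_i+\delta_i\big(v(z_0)\pm K|z-z_0|^2\big).
\]
For large $i$ we have $\pm(U_i-P_{A_i,q_i^\pm})\le3\kappa\delta_i$ on $\partial D$. This follows from Step 1 where $r=r_0$, and from $|V_i|\le1$ where $|z-z_0|=1/4$.

Since $e(A_i,q_i^\pm)=o(\delta_i)$, Proposition \ref{comp} gives $|V_i(y,z_0)-v(z_0)|\le4\kappa+o(1)$ for $r\le r_0$, uniformly in $z_0$. As $\kappa$ was arbitrary, $V_i\to V$ uniformly on $Z_{1/2}$.

\medskip
\emph{Step 3: the new model.} With the notation of \eqref{Vexp}, let $S(y,z)=(-Bz,B^Ty)$ and
\[
A_i'=A_i+\delta_iY,\qquad q_i'=q_i+\delta_iq_0,\qquad\Phi_i(x)=p_i+e^{\delta_iS}\big(x-p_i-\delta_i(a_0,0)\big).
\]
Then $\Phi_i^{-1}(p_i)\in\{z=0\}$ and $\Phi_i(x)=x+\delta_i(Sx-(a_0,0))+o(\delta_i)$. The gradients $\nabla P_i$ converge uniformly to the continuous field $(r^\alpha\omega,0)$. Hence
\[
P_i\circ\Phi_i=P_i-\delta_ir^\alpha\omega\cdot(a_0+Bz)+o(\delta_i).
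\]
Also $P_{A_i',q_i'}=P_i+\delta_i(r^{\mu_2}Y+\widehat{q_0})+o(\delta_i)$. By Step 2 and \eqref{Vexp},
\[
\sup_{Z_\theta}|U_i\circ\Phi_i-P_{A_i',q_i'}|\le\big(\tfrac12\theta^{2+\gamma}+o(1)\big)\delta_i,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $\delta_0=m^\alpha\delta_*$ and $\delta_j=\delta_0\theta^{(1-\alpha+\gamma)j}$. We construct rigid motions $\Psi_j$ and parameters $A_j,q_j$ such that
\[
U^j(x)=\theta^{-(1+\alpha)j}U(\Psi_j(\theta^jx))
\]
has its zero in $Z_1\cap\{z=0\}$ and satisfies $\sup_{Z_1}|U^j-P_{A_j,q_j}|\le\delta_j$. For $j=0$ take the identity and $A=q=0$. To pass from $j$ to $j+1$, apply Proposition \ref{improve} and rescale by $\theta$. We check that its hypotheses persist when $\delta_0$ is small.

Write $q_j=q_j(0)+b_j\cdot z+Q_j(z)$. The construction gives
\[
A_{j+1}=\theta^\sigma(A_j+O(\delta_j)),\qquad Q_{j+1}=\theta^{1-\alpha}(Q_j+O(\delta_j)).
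\]
Summing geometric series, $|A_j|\le C\delta_0\theta^{\sigma'j}$ and $|Q_j|\le C\delta_0\theta^{(1-\alpha)j}$. By \eqref{center} we have $|q_j(0)|\le\delta_j$, and $\tau|b_j|\le2\delta_j+C\tau^2|Q_j|$ for $0<\tau\le1$. The choice $\tau=\theta^{\gamma j/2}$ gives
\[
|b_j|\le C\delta_0\theta^{(1-\alpha+\gamma/2)j}.
\]
Now \eqref{gamma} yields $e(A_j,q_j)\le C\delta_0\delta_j$. By \eqref{center}, the zero of $U^{j+1}$ lies within $C\theta^{-1}\delta_j^{1/(1+\alpha)}$ of the origin. So the induction continues for all $j$.

The recursion also shows that $\theta^{-(1-\alpha)j}Q_j=Q+O(\theta^{\gamma j})$ for some quadratic form $Q$. The linear parts of $\Psi_j$ converge with error $O(\delta_j)$. The points $\Psi_j(0)$ converge with error $O(\theta^j\delta_j)$, and their limit is $p$. Use the limiting motion as the coordinate system. Since the models are uniformly Lipschitz,
\[
U(x)=\theta^{(1+\alpha)j}P_{A_j,q_j}(\theta^{-j}x)+O(\theta^{(2+\gamma)j})\qquad\text{on }Z_{\theta^j/2}.
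\]
Choosing $j$ with $\theta^j$ comparable to $|x|$ and inserting the bounds above, we get
\[
U=U_0+Q(z)+O\big(|x|^{\sigma'}r^{1+\alpha}+r^2+|x|^{2+\gamma/2}\big).
\]
This is \eqref{expansion} with $\gamma_0=\gamma/2$.

It remains to show that $Q$ is positive definite. As $\lambda\to0$, the functions $U_\lambda(y,z)=\lambda^{-2}U(\lambda^{2/(1+\alpha)}y,\lambda z)$ converge locally uniformly to $U_0+Q$. Fix $x_0=(y_0,0)$ with $|y_0|=1$, a unit vector $\zeta\in\R^{n-m}$ and $\kappa>0$. The function $U_\lambda-U_0-Q-\kappa|x-x_0|^2$ has a local maximum at a point $x_\lambda\to x_0$, and $\nabla U_\lambda(x_\lambda)\to(y_0,0)$. Choose $\xi_\lambda=(\tau_\lambda y_0,\zeta)$ perpendicular to $\nabla U_\lambda(x_\lambda)$, so that $\tau_\lambda\to0$. By \eqref{tangential}, $D^2U_\lambda(\xi_\lambda,\xi_\lambda)\ge c$ at $x_\lambda$. In the limit $2Q(\zeta)+2\kappa\ge c$. Hence $Q(\zeta)\ge c/2$.
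\end{proof}

\section{Blow-up Rate and Stability Corollaries.}

\subsection{Corollary \ref{rate}: Shape and Blow-up Rate}
By \eqref{expansion}, $\lambda^{-(1+\alpha)}U(\lambda x)\to c_m|y|^{1+\alpha}$ locally uniformly. Smooth convergence to the cylinder follows from Theorem \ref{small}, as in Step 1 above. Also $U=(1+o(1))(c_m|y|^{1+\alpha}+Q(z))$ near $p$. Since $\frac1{1+\alpha}>\frac12$, this gives $(T-t)^{-1/2}K_t\to\mathcal E$.

Let $\mathsf h(\xi,t)$ and $\mathsf h_{\mathcal E}(\xi)$ be the support functions of $K_t$ and $\mathcal E$. Then $\mathsf h/\sqrt{T-t}\to\mathsf h_{\mathcal E}$ uniformly, and $F=-\partial_t\mathsf h$. Fix $\kappa\in(0,1)$ and put $\tau=\kappa(T-t)$. By Theorem \ref{harnack},
\[
(1-o(1))\frac{\mathsf h(\xi,t-\tau)-\mathsf h(\xi,t)}\tau\le F(\xi,t)\le(1+o(1))\frac{\mathsf h(\xi,t)-\mathsf h(\xi,t+\tau)}\tau.
\]
Let $t\to T$ and then $\kappa\to0$. We obtain $\sqrt{T-t}\,F(\xi,t)\to\frac12\mathsf h_{\mathcal E}(\xi)$ uniformly in $\xi$. Taking the maximum over $\xi$ proves the corollary. \qed

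\subsection{Corollary \ref{stable}: Stability}
Suppose $K_0$ develops a nondegenerate $m$-cylindrical singularity at $p=0$. After a rotation and a dilation it satisfies the hypothesis of Theorem \ref{reg} on $Z_2$, with $\delta_*/2$ in place of $\delta_*$.

A Hausdorff nearby body $K_0'$ lies between $(1-\kappa)K_0$ and $(1+\kappa)K_0$ with $\kappa$ small. By avoidance its flow lies between the corresponding dilated flows. Thus, as $\kappa\to0$, we have $T'\to T$, $p'\to0$, and $U'\to U$ locally uniformly in the interior of $K_0$. So Theorem \ref{reg} applies to $U'(p'+\cdot)$. This proves openness, and Section 7 shows that the set is nonempty. The last assertion is the case $m=1$. \qed

\section{Classification of Type II Singularities of Surfaces.}

Now $n=2$, $m=1$ and $\frac12<\alpha<1$. The body
\[
\widetilde K_t=(T-t)^{-1/(1+\alpha)}(K_t-p)
\]
generates a solution which shrinks to $0$ at time $1$. Let $\iota(t)$ be its inradius and $d(t)$ its diameter. We show that a long body that is not flat must become cylindrical, and that flatness cannot build up.

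The first lemma says that thin edges recede quickly. Quadratic barriers in a slab are familiar for $\alpha=1$; compare White's expanding hole theorem \cite{Wh}. Write points as $(x',x_3)$ with $x'=(x_1,x_2)$.

\begin{lem}\label{edge}
There are constants $C_1,C_2$ with the following property. Let a solution shrink to $0$ at time $1$. Suppose $K_{t_0}\subset\{x_1\le L\}$ and
\[
K_{t_0}\cap\{|x'|\le4L\}\subset\{|x_3-\ell(x')|\le w\},
\]
where $\ell$ is affine with $|\nabla\ell|\le1$, and $L\ge C_1w$. Then $1-t_0\le C_2Lw^\alpha$.
\end{lem}

\begin{proof}
Let $f=x_1+(x_3-\ell)^2/w-x_2^2/L$, and consider its maximum on $K_t\cap\{x_1\ge-2L,\ |x_2|\le2L\}$. This maximum lies in $[0,2L]$, because $0\in K_t$. We have $f<0$ where $x_1=-2L$ or $|x_2|=2L$.

Put $\zeta=e_3-\nabla\ell$. In this region $\nabla f=e_1+\tau_1e_2+\tau_2\zeta$ with $|\tau_1|\le4$ and $|\tau_2|\le2$. So $|\nabla f|$ is comparable to $1$, and the component of $\zeta$ perpendicular to $\nabla f$ has length at least $c$. The maximum is therefore attained on $M_t$, at a point where
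\[
H\ge\frac{\Delta f-D^2f(\nu,\nu)}{|\nabla f|}\ge\frac cw-\frac CL\ge\frac c{2w},
\]
provided $C_1$ is large. Hence the maximum decreases at a rate at least $cw^{-\alpha}$ for $t_0\le t<1$.
\end{proof}

\begin{lem}\label{needle}
If $\iota(t_i)\ge\epsilon>0$ and $d(t_i)\to\infty$ for some times $t_i$, then the singularity is nondegenerate $1$-cylindrical.
\end{lem}

\begin{proof}
Necessarily $t_i\to T$. Put $K^i=\widetilde K_{t_i}$ and let $U_i$ be the corresponding rescaling of $U$. Then $K^i=\{U_i\le1\}$, and the domains of the $U_i$ exhaust $\R^3$.

\medskip
\emph{Step 1: a limiting cross-section.} Let $a_1\le a_2\le a_3$ be the semi-axes of the John ellipsoid of $K^i$. Along the flow of $K^i$ the area is at most $Ca_2a_3$. The integral of $H$, which is a multiple of the mean width, is at most $Ca_3$. The volume is lost in unit time at the rate $\int H^\alpha$, so H\"older's inequality gives
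\[
a_1a_2a_3\le Ca_3^\alpha(a_2a_3)^{1-\alpha}.
\]
Thus $a_1a_2^\alpha\le C$, and $a_2$ is bounded.

After rotations, all the $K^i$ lie within a fixed distance of the $z$-axis. A subsequence converges locally to a closed convex set $K^\infty$ which contains a half of that axis, say the positive half. Let $\Gamma$ be the closure of the projection of $K^\infty$ to the $y$-plane. It is bounded, and it has interior points. Indeed, otherwise Lemma \ref{edge} would apply to $K^i$ with $x_2=z$, with $L$ fixed and with $w\to0$.

Let $\Gamma_t$ be the flow of $\Gamma$ given by Theorem \ref{curves}, shrinking to $y_0$ at time $T_\Gamma$. Let $G=T_\Gamma-t$ on $\partial\Gamma_t$. Smooth convergence to a circle shows that, on each $\Gamma_t$ with $t>0$, $G$ is a profile centered at $y_0$ with $E=0$.

\medskip
\emph{Step 2: a lower bound for $U_i$.} The slices of $K^\infty$ increase with $z$ and exhaust the interior of $\Gamma$. So for $t>0$ and any $R$ there is $z_0$ such that $D=\Gamma_t\times[z_0-R,z_0+R]\subset K^i$ for large $i$. Apply the upper bound of Proposition \ref{comp} with $q=(T_\Gamma-t)(z-z_0)^2/R^2$, and evaluate at $(y_0,z_0)$. It gives $0\le1-(T_\Gamma-t)+O(1/R)$. Hence $T_\Gamma\le1$.

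Next dilate the curve flow about $y_0$ by a factor slightly larger than $1$. Start it at a positive time so small that its initial region $\Gamma^+$ contains $\Gamma$ in its interior. Call its profile $G^+$ and its lifetime $T^+$. For large $i$ the set $D=K^i\cap\{|z|\le R\}$ lies in $\Gamma^+\times\R$. With $q=-z^2/R^2$ we have $U_i-G^+-q\ge1-T^+$ on $\partial D$. The lower bound of Proposition \ref{comp} gives
\[
U_i\ge G^++1-T^+-O(1/R)\qquad\text{on }K^i\cap\{|z|\le3\}.
\]
Let $i\to\infty$, then $R\to\infty$, and then $\Gamma^+\to\Gamma$. Evaluating at the origin shows $y_0=0$. Since $U_i>1\ge G$ outside $K^i$, we obtain $U_i\ge G-o(1)$ uniformly on $\Gamma\times[-3,3]$.

Now $\lambda^{-(1+\alpha)}G(\lambda y)\to U_0$ as $\lambda\to0$. A diagonal argument therefore gives rotated rescalings $\widetilde U_j$ of $U$ such that
\begin{equation}\label{oneside}
\widetilde U_j(0)=0,\qquad\widetilde U_j\ge U_0-o(1)\quad\text{uniformly on }Z_3.
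\end{equation}

\medskip
\emph{Step 3: the matching upper bound.} We claim that $\widetilde U_j\to U_0$ uniformly on $Z_1$. Theorem \ref{reg} then finishes the proof.

If the claim fails, then along a subsequence $\widetilde U_j(x_j)\ge U_0(x_*)+2\kappa$, where $x_j\to x_*\in Z_1$ and $\kappa>0$. By convexity of the sublevel sets, the same lower bound holds on a half-space with $x_j$ on its boundary. Passing to a further subsequence, we find a fixed ball $\mathcal B\subset Z_2\setminus\{r=0\}$ on which $\widetilde U_j\ge U_0+\kappa$. Let $r_*<2$ be the value of $r$ at its center.

On $D=\{r_*/8\le r\le r_*,\ |z|\le3\}$ solve $\mathcal LV=0$, with $V=0$ on $|z|=3$. As initial values on $r=r_*$ take a nonzero smooth function $V\ge0$ supported in $\mathcal B$. By the strong maximum principle, $V\ge c>0$ on $\Sigma=\{r=r_*/4,\ |z|\le1\}$. For a small fixed $\tau>0$ put
\[
W=U_0+\tau V+\tau^{3/2}(r-r_*-1).
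\]
Then $\nabla W\ne0$ and $N[W]=\tau^{3/2}/(\alpha r)+O(\tau^2)>0$ on $D$. For large $j$ we have $W<\widetilde U_j$ on $r=r_*$ and on $|z|=3$. The values of $W$ on $\Sigma$ are positive and exceed those on $r=r_*/8$. So if $\{\widetilde U_j\le W\}$ met $\Sigma$, the maximum of $W$ on that set would be attained in the interior of $D$, contrary to Lemma \ref{touch}. Thus
\[
\widetilde U_j>W\ge U_0+c\tau/2\qquad\text{on }\Sigma.
\]

Finally take $D'=\{r\le r_*/4,\ |z|\le1\}$ and $q=\tau'(\frac12-z^2)$, where $0<\tau'<c\tau/2$. Then $\widehat q=\tau'(\frac12-z^2+\alpha r^2)$ is at most $\tau'$ on $D'$ and is negative where $|z|=1$. By \eqref{oneside} and the last display, $\widetilde U_j-U_0-\widehat q\ge-o(1)$ on $\partial D'$. Proposition \ref{comp}, evaluated at the origin, gives $-\tau'/2\ge-C\tau'^2-o(1)$. This is false for small $\tau'$.
\end{proof}

The next lemma is where we use $\alpha>1/2$. It says that a flat body loses its edges before it loses its thickness. The idea goes back to X.-J.~Wang's work \cite{XW} on convex ancient solutions for $\alpha=1$. The same threshold $1/2$ occurs for ancient curves in a strip \cite{BC}.

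\begin{lem}\label{pancake}
There are $\epsilon_1,c_0>0$ with the following property. If $\iota(t)\le\epsilon_1$, then there is $t'\in(t,T)$ with $\iota(t')\ge c_0$, and $\iota\ge c_0\,\iota(t)/(1+d(t))$ on $[t,t']$.
\end{lem}

\begin{proof}
Let $K_s$, $0\le s<1$, be the flow of $\widetilde K_t$. The width of a convex body is at most a constant times its inradius, so we may assume $K_0\subset\{|x_3|\le w_0\}$ with $w_0=C\iota(t)$. Let $L(s)$ be the radius of the largest disc about $0$ in the projection of $K_s$ to the $x'$-plane. After a horizontal rotation, $K_s\subset\{x_1\le L(s)\}$. Lemma \ref{edge} gives $1\le C_2w_0^\alpha\max\{L(0),C_1w_0\}$. Hence $L(0)\ge1$ if $\epsilon_1$ is small.

Write $K_s=\{f^-(x',s)\le x_3\le f^+(x',s)\}$, and put $w=f^+(0,0)-f^-(0,0)\le2w_0$. Let $\ell^\pm$ be the tangent affine functions of $f^\pm(\cdot,0)$ at $0$. Their slopes are at most $2w_0/L(0)\le1$, and $\ell^-\le f^-\le f^+\le\ell^+$ at all times. Since $\ell^+-\ell^-\ge0$ on the disc of radius $L(0)$,
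\begin{equation}\label{wedge}
\ell^+-\ell^-\le w\big(1+|x'|/L(0)\big).
\end{equation}
The body $K_0$ has a vertical chord of length $2\iota(t)$, so $w\ge2\iota(t)/(1+d(t))$.

By \eqref{wedge} we may apply Lemma \ref{edge} at any time $s$, with $\ell=\ell^-$ and with $5w$ in place of $w$. We obtain $1-s\le Cw^\alpha\max\{L(s),5C_1w\}$. Put $R(s)=c_1(1-s)w^{-\alpha}$ with $c_1$ a small constant, and let $\Lambda>5C_1$ be a large constant. Then $L(s)\ge2R(s)$ up to the time $s_1$ at which $R(s_1)=\Lambda w$. Once $\Lambda$ is fixed, we have $s_1>0$ for small $\epsilon_1$.

Let $s\le s_1$ and $R=R(s)$. On the disc $B_{2R}$, the concave function $f^+-\ell^-$ and the convex function $f^--\ell^-$ take values in $[0,2w]$. So their gradients are at most $2w/R$ on $B_R$, and $\int_{B_R}|\Delta f^\pm|\le4\pi w$. On $B_R$ we also have $|\partial_sf^\pm|\le CH^\alpha\le C|\Delta f^\pm|^\alpha$.

Let $\bar w(s)$ be the average of $f^+-f^-$ over $B_{R(s)}$. The averages of a concave function over concentric discs do not decrease as the discs shrink. So Jensen's inequality gives $\bar w'\ge-C(w/R^2)^\alpha$. Concavity also gives $\bar w(0)\ge w/2$. Since $2\alpha>1$,
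\[
\bar w(s_1)\ge\frac w2-Cw^{2\alpha}\int_{\Lambda w}^\infty R^{-2\alpha}\,dR\ge\frac w2-C\Lambda^{1-2\alpha}w\ge\frac w4
\]
for a suitable choice of $\Lambda$.

The part of $K_{s_1}$ over $B_{\Lambda w}$ is therefore a convex set with volume at least $cw^3$ and diameter at most $Cw$. It contains a ball of radius $cw$, and so does every earlier $K_s$. Since $1-s_1=\Lambda w^{1+\alpha}/c_1$, both assertions hold when $t'$ is the time corresponding to $s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Suppose (2) fails. By Lemma \ref{needle}, for each $\epsilon>0$ there is $D(\epsilon)$ such that $\iota(t)\ge\epsilon$ implies $d(t)\le D(\epsilon)$.

Fix $\epsilon<\min\{\epsilon_1,c_0,\iota(0)\}$. If $\iota(t)<\epsilon$, let $t_1$ be the last earlier time at which $\iota=\epsilon$. The time $t'$ that Lemma \ref{pancake} associates with $t_1$ must exceed $t$, because $\iota(t')>\epsilon$. Hence $\iota(t)\ge c_0\epsilon/(1+D(\epsilon))$.

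So $\iota$ is bounded below on $[0,T)$, and consequently $d$ is bounded above. For $t\ge T/2$, Theorem \ref{harnack} gives
\[
H^\alpha\le C\,\frac{\operatorname{diam}K_t}{T-t}\le C(T-t)^{-\alpha/(1+\alpha)}.
\]
This is (1). The two alternatives exclude each other by Corollary \ref{rate}.
\end{proof}

\section{Explicit Examples of Theorem \ref{reg}.}

All sufficiently long ellipsoids
\[
K_0=\{|y|^2+|z|^2/L^2\le1\}
\]
satisfy the hypothesis of Theorem \ref{reg} after dilation by $2$. To see this, use the normalization of Section 2.2 and put $c=1/(1+\alpha)$ and $q=c|z|^2/L^2$. On $\partial K_0$ we have $U=T$ and
\[
U_0\le c\le U_0+q,
\]
since $r^2\le r^{1+\alpha}\le1$ there. Apply Proposition \ref{comp} on $D=K_0$ with $G=U_0$ and $\epsilon=O(1/L)$. Use the zero polynomial for the lower bound and $q$ for the upper bound. As $L\to\infty$ we get
\[
T-c-o(1)\le U-U_0\le T-c+q+o(1)\qquad\text{on }K_0.
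\]
By symmetry $p=0$. Evaluating there shows $T\to c$, so $U\to U_0$ uniformly on $Z_{1/2}$, as required.

Thus for $\frac m{m+2}<\alpha<1$ every such ellipsoid with $L$ large develops a nondegenerate $m$-cylindrical singularity, and so does every smooth strictly convex body sufficiently close to it in Hausdorff distance. This completes the proof of Corollary \ref{stable}.

\begin{thebibliography}{99}

\bibitem{A94} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z. 217 (1994), 179--197.

\bibitem{A98} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998), 315--371.

\bibitem{A03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003), 443--459.

\bibitem{A07} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007), 17--33.

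\bibitem{AGN} B. Andrews, P. Guan and L. Ni, \emph{Flow by powers of the Gauss curvature}, Adv. Math. 299 (2016), 174--201.

\bibitem{AMZ} B. Andrews, J. McCoy and Y. Zheng, \emph{Contracting convex hypersurfaces by curvature}, Calc. Var. Partial Differential Equations 47 (2013), 611--665.

\bibitem{BC} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, \emph{Ancient solutions for flow by powers of the curvature in $\R^2$}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.

\bibitem{Ca} L. Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Differentiability of the arrival time}, Comm. Pure Appl. Math. 69 (2016), 2349--2363.

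\bibitem{GLM} S. Gao, H. Li and H. Ma, \emph{Uniqueness of closed self-similar solutions to $\sigma_k^\alpha$-curvature flow}, NoDEA Nonlinear Differential Equations Appl. 25 (2018).

\bibitem{Hu} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{S05} F. Schulze, \emph{Evolution of convex hypersurfaces by powers of the mean curvature}, Math. Z. 251 (2005), 721--733.

\bibitem{S06} F. Schulze, \emph{Convexity estimates for flows by powers of the mean curvature}, with an appendix by F. Schulze and O. Schn\"urer, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 5 (2006), 261--277.

\bibitem{SN} G. Silva Neto, \emph{Nonuniqueness of closed convex self-shrinkers of the flows by powers of the $r$-mean curvatures}, arXiv:2612.47567.

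\bibitem{XW} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011), 1185--1239.

\bibitem{YW} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013), 671--697; arXiv:1111.5888.

\bibitem{Wh} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\end{thebibliography}

\end{document}
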